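\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Ot}{\widetilde{O}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wm}{w_{\max}}
\newcommand{\pmx}{p_{\max}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\LP}{\mathrm{LP}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ZOK}{\textsc{0-1-Knapsack}}
\newcommand{\BK}{\textsc{Bounded Knapsack}}
\newcommand{\UK}{\textsc{Unbounded Knapsack}}

\title{0-1-Knapsack with Small Weights and Profits\\ via Monotone Min-Plus-Convolution}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Bringmann and Cassis solved Unbounded Knapsack exactly in time $\Ot(n+(\wm+\pmx)^{1.5})$ and approximated it weakly in time $\Ot(n+1/\eps^{1.5})$. We reach both exponents when the supply of items is limited.
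\begin{itemize}
\item \emph{Exact Algorithm:} For every fixed $\eta>0$, we solve 0-1-Knapsack and Bounded Knapsack in expected time
\[
\Ot\big(n+\min\{\wm\sqrt{\pmx},\ \pmx\sqrt{\wm}\}^{1+\eta}\big),
\]
where $\wm$ and $\pmx$ are the largest weight and profit of an item. In terms of $\wm+\pmx$ the exponent is $1.5+\eta$. The best previous exponent was about $1.96$ [Zhou '26, Chen, Mao, Zhang '26].
\item \emph{Approximation with Resource Augmentation:} We give a weak approximation scheme for 0-1-Knapsack that runs in time $\Ot(n+1/\eps^{1.5})$. The best previous bound was $\Ot(n+1/\eps^{1.75})$ [Chen, Lian, Mao, Zhang '25].
\end{itemize}
Both algorithms are reductions to Min-Plus-Convolution of monotone sequences with bounded entries. The second reduction loses only logarithmic factors.
\end{abstract}

\section{Introduction}

This paper shows that two Knapsack algorithms which rely on an unlimited supply of items have counterparts, with essentially the same running time, for limited supply.

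\paragraph*{Exact Pseudopolynomial Algorithms for \ZOK{}}
An instance of \BK{} consists of a capacity $W$ and $n$ records, each with a weight $w_i$, a profit $p_i$ and a number $u_i$ of available copies. We look for a selection of weight at most $W$ whose profit $\OPT$ is as large as possible. The cases $u_i=1$ and $u_i=\infty$ are \ZOK{} and \UK{}.

Bringmann and Cassis~\cite{BC22} observed that Knapsack gets easier when weights and profits are both small. Using the bounded monotone convolution algorithm of Chi, Duan, Xie and Zhang~\cite{CDXZ22}, they solved \UK{} in time $\Ot(n+(\wm+\pmx)^{1.5})$. For \ZOK{} their bound is $\Ot(n+(W+\OPT)^{1.5})$, and $W$ and $\OPT$ can exceed $\wm$ and $\pmx$ by a factor of $n$. Bringmann, D\"urr and Polak~\cite{BDP24} removed one of the two large parameters, obtaining $\Ot(n+W\sqrt{\pmx})$ and $\Ot(n+\OPT\sqrt{\wm})$.

With item parameters alone, Bringmann~\cite{Bri24} and Jin~\cite{Jin24} achieved $\Ot(n+\wm^2)$ and asked for a bound that is subquadratic in $\wm+\pmx$. After Alman and Vassilevska Williams~\cite{AV26} found a truly subquadratic algorithm for general Min-Plus-Convolution, Zhou~\cite{Zho26} answered this question with exponent $1.961$. Chen, Mao and Zhang~\cite{CMZ26c} lowered it to $1.9602$. We bring the exponent down to that of the unbounded problem.

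\begin{theorem}\label{thm:exact}
For every fixed $\eta>0$, \BK{}, and hence \ZOK{}, can be solved in expected time
\[
\Ot\big(n+\min\{\wm\sqrt{\pmx},\ \pmx\sqrt{\wm}\}^{1+\eta}\big).
\]
\end{theorem}

Up to the factor caused by $\eta$, this replaces $W$ by $\wm$ and $\OPT$ by $\pmx$ in the bounds of~\cite{BC22,BDP24}. It improves on~\cite{Zho26,CMZ26c} whenever each of $\wm,\pmx$ is at most the $1.92$-th power of the other. See Table~\ref{tab}.

\begin{table}[t]
\caption{Selected exact algorithms for \ZOK{}.}\label{tab}
\centering
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{|ll|}
\hline
Running Time & Reference\\
\hline
$\Ot(n+(W+\OPT)^{1.5})$ & \cite{BC22}\\
$\Ot(n+\min\{W\sqrt{\pmx},\ \OPT\sqrt{\wm}\})$ & \cite{BDP24}\\
$\Ot(n+\min\{\wm,\pmx\}^2)$ & \cite{Bri24,Jin24}\\
$\Ot(n+\min\{\wm,\pmx\}^{1.961})$ & \cite{Zho26}\\
$\Ot(n+\wm^{1.9602})$ & \cite{CMZ26c}\\
$\Ot(n+\min\{\wm\sqrt{\pmx},\ \pmx\sqrt{\wm}\}^{1+\eta})$ & \textbf{Theorem~\ref{thm:exact}}\\
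\hline
\end{tabular}
\end{table}

\paragraph*{Weak Approximation for \ZOK{}}
A \emph{weak} approximation scheme returns a solution with profit at least $(1-\eps)\OPT$ and weight at most $(1+\eps)W$. For \UK{}, time $\Ot(n+1/\eps^{1.5})$ suffices~\cite{BC22}. For \ZOK{}, the best known bound is $\Ot(n+1/\eps^{1.75})$, due to Chen, Lian, Mao and Zhang~\cite{CLMZ25}. Without resource augmentation it is $\Ot(n+1/\eps^{1.981})$~\cite{CLMZ26}. We close the gap between the two weak schemes.

\begin{theorem}\label{thm:weak}
\ZOK{} has a weak approximation scheme that runs in time $\Ot(n+1/\eps^{1.5})$ and succeeds with high probability.
\end{theorem}

\paragraph*{What remains open}
Theorem~\ref{thm:exact} falls short of the bound $\Ot(n+\wm\sqrt{\pmx})$ by an arbitrarily small polynomial factor. The recent \textsc{Subset Sum} algorithms with time $O(n+\wm^{1+o(1)})$~\cite{CMZ26a,JM26} have a loss of the same kind. We also do not get below the exponent $1.5$. By the reductions in~\cite{BC22}, doing so in either theorem would beat $N^{1.5}$ for deciding whether a given sequence bounds a bounded monotone convolution of length $N$.

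\subsection{Technical Overview}

\paragraph*{Exact algorithm}
View the items as vectors $(p_i,w_i)$, so that the fractional solutions form a zonotope. We recursively compute the best solutions in a window that is only slightly larger than the items. Near the boundary of the zonotope, items that point across the boundary are essentially decided. We handle them by a few convolutions and recurse on the others in a thinner window. Far from the boundary, either a small reserve of items repairs every rounded fractional solution, or there is a hidden integer coordinate in which all items are tiny. In the latter case we append this coordinate and recurse.

This outline, with its thin regions, reserves and lifts, is due to Chen, Mao and Zhang~\cite{CMZ26a,CMZ26b}. Jin and Mao~\cite{JM26} used related ideas, and Zhou~\cite{Zho26} and~\cite{CMZ26c} combined the outline with general Min-Plus-Convolution. We need two things that these reductions do not provide.

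First, their tables are indexed by boxes in higher-dimensional lattices and are not monotone. We replace the weights in a box with $V$ points by integers of size $O(V)$, preserving both sums and order (Lemma~\ref{lem:compress}). Such maps were studied by Amirkhanyan, Bush and Croot~\cite{ABC18}. A convolution then costs about $V\sqrt{\pmx}$. This is linear in $V$, so it suffices that the volumes of all windows sum to about $\wm$.

Second, the geometric work must be almost linear in $V$, whereas it is $V^{3/2}$ in~\cite{CMZ26c}. We shrink windows so slowly that each has only few children, and we can afford a separate linear program for every child. We prove this version of the recursion from scratch in Section~\ref{sec:exact}.

\paragraph*{Weak approximation}
As in~\cite{CLMZ25}, we group items of similar weight and profit and describe a solution by its difference from a greedy prefix. We distribute the items randomly over the leaves of a binary tree, as in~\cite{Bri17,CMWW19}, and merge upwards. Low levels of the tree need high precision, so their tables might be large. We show that this does not happen for a good solution with the \emph{fewest} changes. If the tables on one level were large, a theorem of Lev~\cite{Lev10} would give an equally good solution with fewer changes. A similar distinction between sparse and dense levels appears in the \textsc{Partition} algorithm of~\cite{CLMZ24}. Here the dense case needs no algorithm at all. The details are in Section~\ref{sec:weak}.

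\section{Preliminaries}

Weights and profits of the input are positive integers. We call each copy of a record an \emph{item}, and write $w(X)$ and $p(X)$ for the total weight and profit of a set $X$ of items. The notation $\Ot$ hides factors polylogarithmic in $n$, $1/\eps$ and the input numbers. The \emph{greedy order} sorts items by non-increasing $p_i/w_i$.

\paragraph*{Lists}
A \emph{list} is a finite set of pairs (weight, profit). The pair $(w,p)$ \emph{dominates} $(w',p')$ if $w\le w'$ and $p\ge p'$. A list dominates a set $X$ if one of its pairs dominates $(w(X),p(X))$. We always delete pairs that are dominated by another pair of the same list. The \emph{Pareto sum} $L_1\oplus L_2$ is what remains of $L_1+L_2$ after this deletion.

\begin{theorem}[\cite{CDXZ22,BDP24}]\label{thm:conv}
The $(\max,+)$-convolution of two non-decreasing sequences of length at most $N$ with entries in $\{0,\dots,M\}$ can be computed in expected time $\Ot(N\sqrt M)$.
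\end{theorem}

Consider two integer lists, each with weights in an interval of length $N$ and profits in an interval of length $M$. For each list, tabulate the best profit with weight at most $x$ as a function of $x$. The steps of the convolution of the two tables are the Pareto sum, so it takes expected time $\Ot(N\sqrt M)$. A given pair of $L_1\oplus L_2$ can be split into its two summands by scanning $L_1$ and searching in $L_2$. We recover solutions by repeating this backwards through the computation.

\paragraph*{Few changes}
We often describe a set $X$ by its symmetric difference with a reference set $Y$. An item then contributes its \emph{signed pair}, which is $-(w_i,p_i)$ for $i\in Y$ and $(w_i,p_i)$ otherwise. The next lemma is a standard form of color coding.

\begin{lemma}\label{lem:few}
Given $m$ pairs and $\kappa\ge1$, call a sum of at most $\kappa$ of the pairs \emph{short}. A list of short sums that dominates all short sums can be computed with $\Ot(\kappa^5)$ Pareto sums and unions and additional time $\Ot(\kappa^2m)$. In each Pareto sum, $L_1$, $L_2$ and $L_1+L_2$ consist of short sums.
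\end{lemma}
\begin{proof}
Number the pairs from $1$ to $m$. The product of the differences of at most $\kappa$ numbers has at most $\kappa^2\log_2m$ prime divisors. So they are distinct modulo one of the first $\lfloor\kappa^2\log_2m\rfloor+1$ primes. For each such prime, put the pairs into buckets by residue. Let $L_{b,j}$ be the list for taking at most $j\le\kappa$ pairs from distinct buckets among the first $b$. It is the union of $L_{b-1,j}$ and the Pareto sum of $L_{b-1,j-1}$ with bucket $b$. Return the union of the final lists over all primes.
\end{proof}

\section{Exact Algorithm for \BK{}}\label{sec:exact}

Fix $\eta\in(0,1/2]$, and let $\Delta$ be the maximum of $\wm+\pmx$ and a sufficiently large constant depending on $\eta$. We prove the following.

\begin{theorem}\label{thm:main}
\BK{} can be solved in expected time $\Ot(n+\wm\sqrt{\pmx}\cdot\Delta^{c\eta})$, where $c$ is an absolute constant.
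\end{theorem}

This implies Theorem~\ref{thm:exact}. The first term of the minimum follows by rescaling $\eta$. For the second we pass to complements, as in~\cite{PRW21}. Let $U$ be the set of all items. Profit $P$ is achievable if and only if some set with profit at most $p(U)-P$ has weight at least $w(U)-W$. This is a Knapsack instance with weights and profits interchanged, and we binary search for $P$.

\subsection{Preparations}

\paragraph*{Geometry}
For a convex set $Q$, let $\#Q$ be the number of its integer points. Symmetric sets are always symmetric about the origin. The following facts are standard, see~\cite[Chapter~3]{TV06}.

\begin{fact}\label{fact:count}
Let $d=O(1)$, and let $Q$ be a symmetric convex body in a rational subspace $S\subseteq\R^d$.
\begin{enumerate}
\item[(a)] For $\lambda\ge1$, every translate of $\lambda Q$ has $O(\lambda^d\,\#Q)$ integer points.
\item[(b)] If the integer points of $Q$ span $S$, then $\#Q=\Theta(\vol(Q)/\det(S\cap\Z^d))$.
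\item[(c)] There are linearly independent $u_1,\dots,u_s\in\Z^d$ and integers $N_j\ge1$ with $\prod_jN_j=O(\#Q)$ such that each integer point of $Q$ equals $\sum_j\lambda_ju_j$ for integers $|\lambda_j|\le N_j$.
\end{enumerate}
\end{fact}

For a polytope, the vectors in (c) are found by LLL reduction with respect to an approximating ellipsoid.

Some of our polytopes are given by an oracle for linear optimization. With polynomially many calls, the ellipsoid method then solves separation, optimizes under additional constraints, and writes a point as a convex combination of vertices~\cite{GLS88}. We use this freely. Dimensions and bit lengths will be $\Ot(1)$, so the number of calls is $\Ot(1)$.

The \emph{width} of $Q$ in direction $k$ is $\max_Qk-\min_Qk$. The \emph{lattice width} is its minimum over nonzero integer $k$.

\begin{fact}\label{fact:flat}
For each fixed $\gamma>0$ there are $f(r)=O(2^{\gamma r})$ and a polynomial-time algorithm that, given a full-dimensional polytope $Q\subseteq\R^r$ by an oracle, finds a nonzero integer direction whose width is at most $f(r)$ times the lattice width. If the lattice width exceeds $f(r)$, it also finds an integer point of $Q$.
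\end{fact}

This combines three known results. The polytope can be approximated by an ellipsoid within a factor $\mathrm{poly}(r)$~\cite{GLS88}. Shortest and closest lattice vectors can be approximated within a factor $O(2^{\gamma r/2})$ in polynomial time~\cite{Sch87,Kan87}. The covering radius of a lattice times the length of a shortest nonzero dual vector is at most $r/2$~\cite{Ban93}.

\paragraph*{Compressing weights}
The next lemma is the link to monotone convolution.

\begin{lemma}[Compression Lemma]\label{lem:compress}
Let $d=O(1)$ and let $Q\subseteq\R^d$ be a symmetric polytope with $O(1)$ facets. Suppose that for each of two integer lists, the weights are first coordinates of integer points in one translate of $Q$, and the profits lie in an interval of length $M$. Then their Pareto sum can be computed in expected time $\Ot(\#Q\cdot\sqrt M)$.
\end{lemma}
\begin{proof}
Subtract from each list one of its pairs, and apply Fact~\ref{fact:count}(c) to $2Q$. Let $\omega(\lambda)$ be the first coordinate of $\sum_j\lambda_ju_j$. Every weight now equals $\omega(\lambda)$ for some integer $\lambda$ with $|\lambda_j|\le N_j$. We find such representations by sorting this box.

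Consider the polyhedron of all $\psi\in\R^s$ that satisfy, for every integer $\lambda$ with $|\lambda_j|\le4N_j$,
\[
\psi\cdot\lambda\ge1\ \text{ if }\omega(\lambda)>0,\qquad \psi\cdot\lambda=0\ \text{ if }\omega(\lambda)=0.
\]
It contains $\omega$. It contains no line, because every unit vector or its negative gives a constraint. So it has a vertex, and we find one in time $\Ot(\#Q)$ by linear programming in fixed dimension~\cite{Meg84}. Multiply the vertex by the absolute determinant of its defining system. By Cramer's rule we get an integer point $\psi$ of the polyhedron with $|\psi_j|\le s!\prod_{i\ne j}4N_i$.

Hence $\psi\cdot\lambda=O(\#Q)$ on the box. Moreover, $\psi\cdot\lambda$ and $\omega(\lambda)$ have the same sign whenever $|\lambda_j|\le4N_j$ for all $j$. So replacing each weight $\omega(\lambda)$ by $\psi\cdot\lambda$ preserves all comparisons between sums of two weights. Apply Theorem~\ref{thm:conv} and translate back by table lookup.
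\end{proof}

\paragraph*{Nodes}
We use the parameters
\[
\ell=\lceil\Delta^{\eta}\rceil,\qquad C=\lceil\Delta^{\eta^3}\rceil,\qquad J=\lceil2\log_2\Delta\rceil,\qquad K=8\ell J^3,\qquad R=CK.
\]
For $u=(p,a)\in\R\times\R^d$ we write $\bar u=a$, and likewise for sets of points.

\begin{definition}
A \emph{node} consists of
\begin{itemize}
\item a set $U$ of items with vectors $v_i=(p_i,a_i)\in\Z\times\Z^d$, where $a_i$ depends only on $w_i$ and has first coordinate $w_i$,
\item a symmetric polytope $B$ with $v_i\in B\subseteq S$ for all $i\in U$, where $S$ is the span of the $v_i$, and
\item a center $z\in S$.
\end{itemize}
Its \emph{volume} is $V=\#(R\bar B)$. A set $X\subseteq U$ is \emph{relevant} if $v(X)\in z+RB$ and no subset of $U$ has the same weight and larger profit. To \emph{solve} the node is to compute a list that dominates all relevant sets and consists of pairs $(w(X'),p(X'))$ of sets $X'\subseteq U$ with $v(X')\in z+O(R)B$.
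\end{definition}

The second condition on relevant sets passes from $(X,U)$ to $(X\cap U',U')$ for every $U'\subseteq U$.

When we create a node, $B$ and $z$ may not lie in the new span $S$. In that case we \emph{normalize}: we move $z$ to a point of $(z+RB)\cap S$ and replace $B$ by $2B\cap S$. No point of $(z+RB)\cap S$ is lost, and if this set is empty we drop the node. A node without items is solved by the list $\{(0,0)\}$.

We may assume that not all items fit. The root has all items, $d=1$, the box $B=[-\pmx,\pmx]\times[-\wm,\wm]$, and $z=v(Y)$ for the longest feasible greedy prefix $Y$. Both $Y$ and an optimal solution $X$ have weight in $(W-\wm,W]$, and $0\le p(X)-p(Y)\le\pmx$. So $X$ is relevant, and solving the root gives $\OPT$.

Hidden constants may depend on $\eta$ and on the depth of a node, except in exponents of $\Delta$ and $C$. Lemma~\ref{lem:depth} bounds the depth in terms of $\eta$. With this convention, all nodes constructed below have $d=O(1)$, $O(1)$ facets and bit length $\Ot(1)$. They also satisfy $\#\bar B=O(\Delta)$, and the profit coordinate is $O(\pmx)$ on $B$.

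We sort the records of each weight by profit once and store prefix sums. In every node, the items of one weight form an interval of this order. A node has at most $V$ distinct weights, so it is stored in space $\Ot(V)$. Now take any vectors that consist of $p_i$ and a function of $w_i$. Linear optimization over their zonotope takes time $\Ot(V)$, by one binary search per weight.

\paragraph*{A reserve}
We begin each node by setting aside a few items that can repair rounding errors.

\begin{lemma}[Reserve Lemma]\label{lem:reserve}
In time $\Ot(\ell V)$ we can find sets $U_1\subseteq U_0\subseteq U$ with $|U\setminus U_1|\le K$ and an integer matrix $\Gamma$ with $r\le J$ columns such that the following holds for $\Lambda=\Gamma\Z^r$.
\begin{enumerate}
\item[(i)] For $i\in U_1$ we have $a_i=\Gamma b_i$, where $b_i\in\{-1,0,1\}^r$ depends only on $w_i$. All unit vectors occur among the $b_i$.
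\item[(ii)] $a_i\in\Lambda$ for all $i\in U_0$.
\item[(iii)] There is $s_0\in\Lambda\cap K\bar B$ such that for every $\lambda\in\Z^r$ with $\|\lambda\|_\infty\le2\ell$, some subset $G_\lambda\subseteq U_0\setminus U_1$ has $a(G_\lambda)=s_0+\Gamma\lambda$.
\end{enumerate}
\end{lemma}
\begin{proof}
Call a set of items \emph{dissociated} if its subsets have distinct $a$-sums. Such a set has fewer than $J$ items, since otherwise $\Delta^2\le2^J\le\#(J\bar B)=O(J^d\Delta)$. If $D$ is a maximal dissociated subset of some set, then every $a_i$ in that set is a $\{-1,0,1\}$-combination of the vectors of $D$. We find $D$ and these combinations greedily in time $\Ot(V)$, by maintaining the at most $\#(J\bar B)\le V$ values of all combinations. We take items from the ends of their intervals.

Start with $U_0=U$. In one round, remove $4\ell J$ maximal dissociated sets one after the other, and call the rest $U_1$. Let the columns of $\Gamma$ be the vectors of a maximal dissociated subset of $U_1$. This gives (i), and $\Lambda$ is the lattice generated by $U_1$. If (ii) holds, stop. Otherwise set $U_0:=U_1$ and repeat.

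Each failed round removes an item that lies outside the lattice generated by the items of all later rounds. These items form a dissociated set, so fewer than $J$ rounds fail. Thus $|U\setminus U_1|\le4\ell J^3\le K$.

For (iii), assign $4\ell$ of the sets removed in the last round to each column $g_j$ of $\Gamma$. Each of them has subsets $D^+,D^-$ with $a(D^+)-a(D^-)=g_j$. Let $G_\lambda$ use $D^+$ in $2\ell+\lambda_j$ of these sets and $D^-$ in the others, and put $s_0=a(G_0)$.
\end{proof}

\subsection{The Algorithm}

Fix a node and apply Lemma~\ref{lem:reserve}. Let $Z=\sum_{i\in U_1}[0,v_i]$. For a relevant set $X$, write $X_1=X\cap U_1$. Then $v(X_1)\in Z\cap(z+2RB)$.

Cover $z+2RB$ by $O(C^{d+1})$ cells $y+\frac K{10}B$ with integer centers $y\in S\cap(z+3RB)$. Integer centers are available because rounding in a basis of item vectors moves a point by at most $(d+1)B$. Keep the cells that meet $Z$. We call a center $y$ \emph{deep} if $y+13KB\subseteq Z$, and \emph{shallow} otherwise.

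A \emph{branch} consists of sets $U'\subseteq U$ and $Y\subseteq U\setminus U'$, and a list of subsets of $U'$. The list is either computed directly or returned by a child node with item set $U'$. The branch \emph{covers} $X$ if its list dominates $X\cap U'$ and
\[
|(X\setminus U')\triangle Y|\le\kappa:=2(d+1)R.
\]
We construct branches that together cover all relevant sets.

\subsubsection{Deep centers}

\begin{lemma}\label{lem:deep}
Let $y$ be deep. In time $\Ot(V)$ we can construct at most one branch such that every relevant $X$ with $v(X_1)\in y+KB$ is covered. Its list is either computed directly or returned by a \emph{lifted child}. This child has vectors $v_i'=(v_i,k_i)$ for $i\in U_1$, where the integers $k_i$ are not a linear function of the $a_i$. Before normalization its polytope is
\[
B'=\{(u,\xi): u\in B,\ |\xi-\phi(\bar u)|\le C/\ell\}
\]
for some linear function $\phi$.
\end{lemma}
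\begin{proof}
Let $h\ge0$ be maximal with $(h,0)\in B$, and let $y^+=y+9K(h,0)$. Then $y^++4KB\subseteq Z$. Define
\[
P=\Big\{\sum_{i\in U_1}x_ib_i:\ x\in[0,1]^{U_1},\ \sum_{i\in U_1}x_iv_i\in y^++4KB\Big\}+[-\ell,\ell]^r.
\]
The columns of $\Gamma$ lie in $\bar B$ and $\ell r\le K$, so
\begin{equation}\label{eq:proj}
\bar y+4K\bar B\ \subseteq\ \Gamma P\ \subseteq\ \bar y+5K\bar B.
\end{equation}
Let $D=(P-P)\cap\ker\Gamma$. Apply Fact~\ref{fact:flat} with $\gamma=\eta^3/5$ to $D$ and the lattice $\Z^r\cap\ker\Gamma$. Its approximation factor $f$ satisfies $18f^2\le C$. Extend the direction that it returns to a vector $k\in\Z^r$.

\smallskip
\emph{Case 1: $D$ has width at most $C$ in direction $k$.}
By the Hahn--Banach theorem, the restriction of $k$ to $\ker\Gamma$ extends to a linear function $\chi$ with $|\chi|\le C$ on $P-P$. It has the form $\chi=k-\phi\circ\Gamma$, and we find $\phi$ by the ellipsoid method. Put $k_i=k\cdot b_i$. Since $\ell b_i\in P-P$, we have $|k_i-\phi(a_i)|\le C/\ell$, so $v_i'\in B'$. If the $k_i$ were a linear function of the $a_i$, then $k$ would vanish on $\ker\Gamma$, because the $b_i$ span $\R^r$.

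Choose $x^+\in[0,1]^{U_1}$ with $\sum x_i^+v_i=y^+$. Let $\beta^+=\sum x_i^+b_i$, and give the child the center $z'=(y^+,k\cdot\beta^+)$. We have $v(X_1)\in y^++10KB$. Therefore both $\beta^+$ and $\frac23\beta^++\frac13b(X_1)$ lie in $P$, and
\[
|\chi(b(X_1)-\beta^+)|\le3C\le RC/\ell.
\]
Hence $v'(X_1)\in z'+RB'$, and the branch with $U'=U_1$ and $Y=\emptyset$ covers $X$.

\smallskip
\emph{Case 2: the width exceeds $C$, or $\ker\Gamma=0$.}
We claim that
\begin{equation}\label{eq:claim}
\text{each }t\in\Lambda\cap(\bar y+2K\bar B)\text{ equals }a(X')\text{ for some }X'\subseteq U_0\text{ with }v(X')\in y^++6KB.
\end{equation}
Let $t'=t-s_0\in\Lambda\cap(\bar y+3K\bar B)$, and let $F=P\cap\Gamma^{-1}(t')$. By~\eqref{eq:proj}, $F$ is nonempty.

An element of $D$ is a difference $\beta_1-\beta_2$ of two points of $P$ with a common image $t''$. The point $\frac98t'-\frac18t''$ lies in $\bar y+(\frac{27}8+\frac58)K\bar B=\bar y+4K\bar B$, so it is the image of some $\beta_3\in P$. Then $\frac19\beta_j+\frac89\beta_3\in F$ for $j=1,2$. This shows $\frac19D\subseteq F-F$. Hence $F$ has lattice width greater than $C/(18f)\ge f$ within $\Gamma^{-1}(t')$, and it contains an integer point $\beta$. If $\ker\Gamma=0$, then the only point of $F$ is integral because $t'\in\Lambda$.

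Write $\beta=\sum x_ib_i+\mu$ as in the definition of $P$. Without changing $\sum x_i(p_i,b_i)$, we can make all but $r+1$ of the $x_i$ integral. Let $X''=\{i:x_i=1\}$. The integer vector $\lambda=\beta-b(X'')$ has $\|\lambda\|_\infty\le\ell+r+1\le2\ell$. So $X'=X''\cup G_\lambda$ satisfies $a(X')=\Gamma\beta+s_0=t$ and $v(X')\in y^++(4K+r+1+K)B$. This proves~\eqref{eq:claim}.

Now let $X$ be as in the lemma. Then $v(X\cap U_0)\in y+2KB$, and by Lemma~\ref{lem:reserve}(ii) we may apply~\eqref{eq:claim} to $t=a(X\cap U_0)$. Subtracting the two vectors gives
\[
\big(p(X')-p(X\cap U_0)-9Kh,\ 0\big)\in8KB,\qquad\text{so}\qquad p(X')\ge p(X\cap U_0)+Kh.
\]
If $h>0$, this contradicts the relevance of $X$, and no branch is needed. If $h=0$, then on $S$ the profit is a linear function of the other coordinates. We enumerate all $t$ in~\eqref{eq:claim} by Fact~\ref{fact:count}(c) and list their weights and profits. This list covers $X$ with $U'=U_0$ and $Y=\emptyset$.
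\end{proof}

\subsubsection{Shallow centers}

Here one child per center would make the total volume grow too fast. We group the centers by a variant of Macbeath regions~\cite{Mac52}.

\begin{lemma}\label{lem:shallow}
In time $\Ot(C^{O(d^2)}V)$ we can construct $O(C^{d+1})$ branches that cover every relevant $X$ for which $v(X_1)$ lies in the cell of a shallow center. Their lists are returned by \emph{thin children}, which keep the vectors $v_i$. Before normalization, each has a polytope $B'\subseteq O(1)B$ that is full-dimensional in $S$ and has $\vol(B')=O(\vol(B)/C)$. The volumes of these children sum to $O(V\log\Delta)$.
\end{lemma}
\begin{proof}
Write $h_Z(\phi)=\max_Z\phi$. For each shallow $y$, separate a vertex of $y+13KB$ from $Z$. This gives a linear function $\phi_y$ on $S$ with $\max_B\phi_y=1$ and $h_Z(\phi_y)-\phi_y(y)<13K$. Below, $\phi$ ranges over all these functions. Define
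\[
\sigma_\phi(u)=h_Z(\phi)-\phi(u)+K,\qquad \Omega=\{u\in S:\sigma_\phi(u)>0\text{ for all }\phi\}.
\]
Let $\|\cdot\|_B$ be the norm with unit ball $B$. For $u\in\Omega$, let $M_u$ be the unit ball of the norm
\[
\|x\|_u=\max\Big\{\frac{\|x\|_B}{R},\ \max_\phi\frac{|\phi(x)|}{\sigma_\phi(u)}\Big\}.
\]
If $\|u'-u\|_u\le\lambda<1$, then $\sigma_\phi(u')/\sigma_\phi(u)\in[1-\lambda,1+\lambda]$ for all $\phi$, and therefore
\begin{equation}\label{eq:norms}
(1-\lambda)\|x\|_{u'}\le\|x\|_u\le(1+\lambda)\|x\|_{u'}.
\end{equation}
Every center $y$ has $\sigma_\phi(y)\ge0.9K$ because its cell meets $Z$. Thus $0.9KB\subseteq M_y$.

Scan the shallow centers, and \emph{select} $y'$ unless $\|y'-y\|_y\le\frac14$ for some previously selected $y$. Since $\frac14+\frac19<\frac12$, each shallow cell lies in the \emph{region} $y+\frac12M_y$ of a selected center. All regions lie in $z+4RB$.

\smallskip
\emph{The branch of a selected center $y$.}
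Among the functions $\phi/\sigma_\phi(y)$, choose a basis $\psi_1,\dots,\psi_s$ of their span with maximum absolute determinant. Here $s\le d+1$. By Cramer's rule, each of the functions is a combination of this basis with coefficients in $[-1,1]$. Put $|x|=\max_j|\psi_j(x)|$ and $M'=\{x\in RB:|x|\le1\}$. Then $M_y\subseteq M'\subseteq(d+1)M_y$. Define
\begin{align*}
U'&=\{i\in U_1:|v_i|\le1/R\}, & B'&=2(d+1)M'/R,\\
Y&=\{i\in U_1\setminus U':\psi_j(v_i)=|v_i|\text{ for some }j\}, & z'&=y-v(Y).
\end{align*}
For each weight, $U'$ is an interval and $Y$ is a union of $O(1)$ intervals. The vectors of $U'$ lie in $B'$. On $B'$ we have $|\phi_y|=O(\sigma_{\phi_y}(y)/R)=O(1/C)$, while $\max_B\phi_y=1$. This gives the bound on $\vol(B')$.

Suppose that $v(X_1)\in y+\frac12M_y$. For $\psi_j=\phi/\sigma_\phi(y)$ we have
\[
\sum_{\substack{i\in U_1\setminus X_1\\ \psi_j(v_i)>0}}|\psi_j(v_i)|+\sum_{\substack{i\in X_1\\ \psi_j(v_i)<0}}|\psi_j(v_i)|
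=\frac{h_Z(\phi)-\phi(v(X_1))}{\sigma_\phi(y)}\le\frac{\sigma_\phi(v(X_1))}{\sigma_\phi(y)}\le\frac32.
\]
Each item $i$ of $E=(X_1\setminus U')\triangle Y$ contributes $|v_i|$ to the left side for some $j$. Hence $\sum_{i\in E}|v_i|\le\frac32(d+1)$, and so $|E|\le\frac32(d+1)R$. By these two bounds, every signed sum of the vectors of $E$ lies in $\frac32(d+1)M'$. It follows that $v(X\cap U')\in z'+RB'$. Also $|(X\setminus U')\triangle Y|\le|E|+K\le\kappa$. So the branch covers $X$.

\smallskip
\emph{Every line meets $O(\log\Delta)$ regions.}
First fix a point $u$, and consider the selected centers $y$ with $\|u-y\|_y\le\frac34$. By~\eqref{eq:norms}, in the norm $\|\cdot\|_u$ they are within distance $3$ of $u$ and at least $\frac17$ apart. So there are $O(1)$ of them. This settles lines that meet $S$ in at most one point.

Now take a line in $S$, and measure distances on it by $\|\cdot\|_B$. For $u\in\Omega$ on the line, let $\rho(u)$ be the minimum of $R$ and the distance along the line from $u$ to the complement of $\Omega$. By definition, $\|u'-u\|_u=\|u'-u\|_B/\rho(u)$ for all $u'$ on the line.

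Choose a point $u_y$ of the line in each region that it meets. These points lie in a segment of length $8R$. They satisfy $\rho(u_y)\ge0.45K$, since $\sigma_\phi(u_y)\ge0.45K$. Group them by the dyadic range of $\rho$. Each of the $O(\log C)$ groups splits into $O(1)$ parts such that $\|u_{y'}-u_y\|_{u_y}\le\frac18$ within a part. By~\eqref{eq:norms} this gives $\|u_{y'}-y\|_y\le\frac12+\frac3{16}\le\frac34$. Fixing $y'$, we see that each part has $O(1)$ members.

\smallskip
\emph{The sum of volumes.}
Apply this bound to the lines $\R\times\{t\}$ for $t\in\Z^d$. Since the centers are integral,
\[
\sum_{y\text{ selected}}\#\big(\tfrac12\bar M_y\big)=\sum_{y\text{ selected}}\#\big(\bar y+\tfrac12\bar M_y\big)\le O(\log\Delta)\cdot\#(\bar z+4R\bar B)=O(V\log\Delta).
\]
By Fact~\ref{fact:count}(a), the child of $y$ has volume $O(\#(\frac12\bar M_y))$.
\end{proof}

\subsubsection{Combining the branches}

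Consider a branch $(U',Y)$. For each weight, take the $\kappa$ least profitable items of $Y$ and the $\kappa$ most profitable items of $U\setminus(U'\cup Y)$, or all of them if there are fewer. Any $\kappa$ changes to $Y$ can be moved to these items without changing the weight or lowering the profit. Apply Lemma~\ref{lem:few} to their signed pairs, shift the result by $(w(Y),p(Y))$, and form its Pareto sum with the list of the branch. The outcome dominates every set that the branch covers. The node returns the union over all branches.

Every listed set has its vector in $z+O(R)B$. This follows by induction from the choice of the centers $z'$, and from~\eqref{eq:claim} for direct lists. So the node is solved. For the same reason, Lemma~\ref{lem:compress} applies to every Pareto sum, with $Q=O(R)\bar B$ and $M=O(R\pmx)$. Apart from recursive calls, a node therefore takes expected time
\begin{equation}\label{eq:node}
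\Ot\big(C^{O(d^2)}R^6\cdot V\sqrt{\pmx}\big).
\end{equation}

\subsection{Running Time}

\begin{lemma}\label{lem:depth}
Every path from the root contains at most $2/\eta$ lifted children and has length at most $H=3/\eta^3+4/\eta+2$.
\end{lemma}
\begin{proof}
It suffices to consider paths of length at most $H+1$. On these, all hidden constants depend only on $\eta$. We track $\#\bar B$ and $\#B$. They start at $O(\Delta)$ and $O(\Delta^2)$ and never drop below $1$. Each step multiplies them by $O(1)$. For a thin child this is Fact~\ref{fact:count}(a). For a lifted child we also use that the new coordinate ranges over an interval of length $4C/\ell<1$ above each point.

At a deep center, the vectors of $U_1$ span $S$. As the $k_i$ are not a linear function of the $a_i$, the lifted child has $\bar S'=\bar S\times\R$. By Fact~\ref{fact:count}(b), a lift multiplies $\#\bar B$ by $O(C/\ell)=O(\Delta^{-3\eta/4})$. Since $\Delta$ is large, there are at most $2/\eta$ lifts.

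Only lifts raise $\dim S$, and only by one, so at most $2+2/\eta$ steps lower it. Any other step leads to a thin child with the same span, and by Fact~\ref{fact:count}(b) it multiplies $\#B$ by $O(1/C)$. This happens at most $3/\eta^3$ times.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:depth} we always have $d\le3/\eta$. So~\eqref{eq:node} is $\Ot(\Delta^{O(\eta)}V\sqrt{\pmx})$, and it remains to sum the volumes of all nodes.

The root has volume $O(R\wm)$. The thin children of a node have total volume $\Ot(V)$. A lifted child has volume $O(V\cdot RC/\ell)=\Ot(C^2V)$, so all lifted children of a node have total volume $\Ot(C^{d+3}V)$. The depth is constant and each path has at most $2/\eta$ lifts. The total volume is therefore
\[
\Ot\big(R\wm\cdot C^{(3/\eta+3)\cdot2/\eta}\big)=\Ot\big(\wm\Delta^{O(\eta)}\big).
\]
Sorting the input adds $\Ot(n)$.
\end{proof}

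\subsection{Solution Reconstruction}

We trace the optimal pair back through the Pareto sums. This visits one branch per level. If we arrive at a direct list, we run the proof of~\eqref{eq:claim} for the single target $t$ that we need. Fact~\ref{fact:flat} finds $\beta$. We obtain $x$ as a convex combination of $r+2$ vertices of the zonotope of the vectors $(p_i,b_i)$. We then redistribute $x$ within each record so that at most one of its copies is fractional. Gaussian elimination on $r+2$ fractional coordinates at a time leaves at most $r+1$ of them. This takes time $\Ot(n+V)$.

\section{Weak Approximation Scheme for \ZOK{}}\label{sec:weak}

This section is independent of Section~\ref{sec:exact}. Theorem~\ref{thm:weak} is the case $\alpha=1.5$ of the following reduction.

\begin{theorem}\label{thm:weakred}
Let $\alpha\ge1$. Suppose that the $(\max,+)$-convolution of non-decreasing sequences of length $N$ with entries in $\{0,\dots,N\}$ takes expected time $\Ot(N^\alpha)$. Then \ZOK{} has a weak approximation scheme that runs in time $\Ot(n+1/\eps^\alpha)$ and succeeds with high probability.
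\end{theorem}

It suffices to achieve relative error $\Ot(\eps)$, where $\eps$ is a power of two. We restart subroutines that exceed twice their expected time, so all time bounds hold with high probability. To \emph{round a list to unit $u$}, we round weights up and profits down to multiples of $u$. Thus every pair that we compute is dominated by the actual solution that we recover from it.

\subsection{Preparations}

We need Pareto sums of lists that are sparse but close to a line.

\begin{lemma}\label{lem:sparse}
Let $L_1,L_2$ be lists of integer pairs $(x,p)$ with $0\le x-p\le M$. Let $I_j=\{\lfloor x/M\rfloor:(x,p)\in L_j\}$ and $b=|I_1+I_2|$. Then $L_1\oplus L_2$ can be computed in expected time $\Ot((bM)^\alpha)$.
\end{lemma}
\begin{proof}
Compute $I_1+I_2$ in expected time $\Ot(b)$~\cite{CH02}. Choose a random prime $q=\Ot(b)$ so that each element of $I_1+I_2$ is alone in its residue class with probability at least $\frac12$. For a pair with $\lfloor x/M\rfloor=i$, add $4M(i\bmod q)-iM$ to both coordinates. All coordinates are now $O(qM)$, so the Pareto sum of the new lists takes expected time $\Ot((qM)^\alpha)$.

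A sum of two new pairs with $(i\bmod q)+(i'\bmod q)=\sigma$ has both coordinates in $[4M\sigma-2M,4M\sigma+2M)$. So sums with different $\sigma$ do not dominate each other. If $i+i'$ is alone in its residue class, we can undo the shift and obtain all non-dominated sums with this value of $i+i'$. Repeat until every value has been handled, which takes $\Ot(1)$ rounds in expectation.
\end{proof}

\begin{theorem}[Lev~\cite{Lev10}]\label{thm:lev}
Let $q,l\ge1$ and $N\ge3$ be integers with $q\ge2\lceil(l-1)/(N-2)\rceil$. Let $A_1,\dots,A_q\subseteq\{0,\dots,l\}$ have at least $N$ elements each, and suppose that none of them lies in an arithmetic progression with difference greater than $1$. Then $A_1+\dots+A_q$ contains $q(N-1)$ consecutive integers.
\end{theorem}

The main work is the following statement about items of similar size. Here $\mathcal P(t)$ is the optimal profit for capacity $t$.

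\begin{lemma}\label{lem:class}
Consider $n$ items with rational weights and profits in $[1,2)$. Let $k\ge1$ be a power of two with $\delta:=\eps k\le2$. In time $\Ot(n+1/\eps^\alpha)$ we can compute a list that, for each fixed $t\le k$, with high probability has a pair of weight at most $t+\Ot(\delta)$ and profit at least $\mathcal P(t)-\Ot(\delta)$.
\end{lemma}

\subsection{The Algorithm}

We describe the algorithm for Lemma~\ref{lem:class}. Number the items in greedy order and write $e_i=p_i/w_i\in(\frac12,2)$. Let $c_0=2003$, and let $\kappa$ be a sufficiently large multiple of the logarithm of $n/\eps$, where $n$ refers to the original instance.

The output consists of all greedy prefixes and the results of several \emph{runs}. There is a run for every triple $(g,\rho,j)$, where $g\in[\delta,2]$ and $\rho\in[1,k]$ are powers of two and $j\in[0,\min\{k,n-1\}]$ is a multiple of $\rho$. The run looks for solutions that lose at most $g$ against the fractional optimum and differ from $Y=\{1,\dots,j\}$ in $O(\rho)$ items.

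Let $\lambda=e_{j+1}$. Within the run we multiply the weights in all signed pairs by $\lambda$. The signed pair $(x,p)$ of item $i$ then satisfies $x-p=w_i|e_i-\lambda|\ge0$.

For each power of two $m\in[1,\rho]$, \emph{layer $m$} consists of the items with $|e_i-\lambda|\le c_0g/m$ that belong to no layer with larger $m$. We process layer $m$ as follows.
\begin{enumerate}
\item Cut $[1,2)$ into weight cells of length $\delta/m$. In each cell, keep the $c_0m$ items of the layer that are closest to position $j$ inside $Y$, and likewise outside $Y$. Call them \emph{candidates}. A range tree on weights and positions, built once, reports them in time $\Ot(1)$ per cell and per candidate.
\item Assign the candidates independently and uniformly to the $m$ leaves of a complete binary tree. At each leaf, round the signed pairs to unit $\delta/m$ and apply Lemma~\ref{lem:few} with parameter $\kappa$.
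\item At a tree node of height $h\ge1$, round the lists of both children to unit $2^h\delta/m$ and form their Pareto sum.
\end{enumerate}
All these Pareto sums use Lemma~\ref{lem:sparse}. Finally, we round the root lists of all layers to unit $\delta$ and form their Pareto sum. We divide its weights by $\lambda$ and add $(w(Y),p(Y))$. We abort the run if it exceeds a time limit of $\Ot((\rho/\delta)^\alpha)$.

For each $g$ and $\rho$ there are $O(k/\rho)$ runs. So the total time is $\Ot(n+(k/\delta)^\alpha)=\Ot(n+1/\eps^\alpha)$.

\subsection{Correctness}

Fix $t\le k$. We may assume that not all items fit. Let $Y_t=\{1,\dots,j_t\}$ be the longest greedy prefix of weight at most $t$. Let $\lambda_t=e_{j_t+1}$, and let $\LP(t)$ be the fractional optimum. The \emph{loss} of a set $X$ with $w(X)\le t$ is
\begin{equation}\label{eq:loss}
\LP(t)-p(X)=\lambda_t\,(t-w(X))+\sum_{i\in X\triangle Y_t}w_i\,|e_i-\lambda_t|.
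\end{equation}
Let $g^*=\max\{\delta,\LP(t)-\mathcal P(t)\}\le2$. Among the sets with weight at most $t$ and loss at most $g^*$, let $X$ minimize $|X\triangle Y_t|$. Then $p(X)\ge\mathcal P(t)-\delta$.

We analyze one run. Let $g$ be the power of two in $[g^*,2g^*)$. Let $\rho\ge1$ be the largest power of two with $1000\rho\le|X\triangle Y_t|$, or $\rho=1$ if there is none. Since $|X\triangle Y_t|\le2k$, we have $\rho\le k$. Let $j=\rho\lfloor j_t/\rho\rfloor$.

If $\rho=1$, then $Y=Y_t$ and $\lambda=\lambda_t$. Suppose that $\rho>1$. By~\eqref{eq:loss} we have $-4\le w(X)-w(Y_t)<2$. As all weights lie in $[1,2)$, both $X\setminus Y_t$ and $Y_t\setminus X$ have at least $300\rho$ items. Hence all positions $i$ with $|i-j_t|\le5\rho$ exist. For each of them, at least $200\rho$ terms of the sum in~\eqref{eq:loss} are at least $|e_i-\lambda_t|$. Therefore
\begin{equation}\label{eq:near}
w_i\,|e_i-\lambda_t|\le\frac{g}{100\rho}\qquad\text{whenever }|i-j_t|\le5\rho.
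\end{equation}
In both cases it follows that $|\lambda-\lambda_t|\le g/\rho$, that $|X\triangle Y|\le2001\rho$, and that $\sum_{i\in X\triangle Y}|e_i-\lambda|\le c_0g$. So every item of $X\triangle Y$ lies in a layer, and layer $m$ has at most $c_0m$ of them.

The next lemma is the reason why this run is fast. For a set $E$ of items, let $w_\pm(E)=w(Y\triangle E)-w(Y)$.

\begin{lemma}[Sparsity Lemma]\label{lem:sparsity}
Let $G_1,\dots,G_\nu$ be disjoint subsets of layer $m$, and let $s\ge1$ satisfy $\nu s=\Ot(m)$. Put $\gamma=sg/m$ and
\[
A_i=\big\{\lfloor w_\pm(E)/\gamma\rfloor:\ E\subseteq G_i,\ |E|\le s\big\}.
\]
Then $\sum_i|A_i|=\Ot(m/g)$.
\end{lemma}
\begin{proof}
Each set $A_i+\{0,1\}$ lies in an interval of length $l=\lceil4s/\gamma\rceil+2=O(m/g)$. Sort the groups so that $|A_1|\ge|A_2|\ge\cdots$, and let $\theta>0$ be a small absolute constant. We claim that
\[
|A_{8q}|<4l/q+3\qquad\text{for all integers $q$ with }2\le q\le\min\{\theta m/s,\ \nu/8\}.
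\]
Together with $|A_i|\le l$, this gives $|A_i|=O(1+l/i+ls/m)$ for all $i$. Summing over $i$ proves the lemma.

Suppose that the claim fails for $q$. Then $\rho\ge m\ge2/\theta$, so~\eqref{eq:near} applies. Call the $8\rho$ items at positions $j-4\rho+1,\dots,j+4\rho$ \emph{central}. Among the first $8q$ groups, choose $q$ that together contain at most $\rho$ central items. On each side of position $j$, at least $3\rho$ central items lie outside the chosen groups. Call these \emph{free}.

Apply Theorem~\ref{thm:lev} to translates of the chosen sets $A_i+\{0,1\}$, with $N=\lceil4l/q\rceil+2$. Its hypothesis holds because $2\lceil q/4\rceil\le q$. So their sum contains $4l$ consecutive integers. Multiplying by $\gamma$, we get a real interval $I$ of length $(4l-1)\gamma\ge16$ with the following property. Each point of $I$ is within $(q+1)\gamma\le2\theta g$ of $w_\pm(E)$ for some set $E$ of at most $qs\le\theta m$ items from the chosen groups. In particular $I\subseteq[-\rho/2,\rho/2]$.

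Let $t^*=t-2\theta g$, and note that $t^*-w(Y)\in[-\rho/2,2\rho]$. Add free items to $Y$ one at a time, or remove them one at a time. Each step changes the weight by an amount in $[1,2)$. So there is a set $F$ of at most $3\rho$ free items with $t^*-w(Y\triangle F)\in I$. Take the set $E$ for this point of $I$, and let $X'=Y\triangle F\triangle E$. Then $t-4\theta g\le w(X')\le t$.

The set $X'\triangle Y_t$ consists of items of $E$ and at most $4\rho$ items that satisfy~\eqref{eq:near}. Items of $E$ have $|e_i-\lambda_t|\le(c_0+1)g/m$. By~\eqref{eq:loss}, for small $\theta$ the loss of $X'$ is at most
\[
8\theta g+\frac{4g}{100}+2(c_0+1)\theta g\le\frac g2<g^*.
\]
But $|X'\triangle Y_t|\le5\rho<|X\triangle Y_t|$, which contradicts the choice of $X$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:class}]
We show that the run chosen above finishes in time and approximates $X$. Consider layer $m$.

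\smallskip
\emph{Number of candidates.}
Split the candidates into $2c_0m$ groups, each lying inside $Y$ or outside $Y$ and having at most one item per weight cell. Apply Lemma~\ref{lem:sparsity} with $s=1$. An interval of length $g/m$ meets $O(g/\delta)$ cells, so $|G_i|=O(|A_i|\,g/\delta)$. Hence there are $\Ot(m/\delta)$ candidates.

\smallskip
\emph{Time for the tree.}
For height $h\ge0$, let $s=2^h\kappa$ and $\gamma=sg/m$. Let $G_i$ be the set of candidates below the $i$-th node of this height. Every pair formed at that node comes from at most $s$ items of $G_i$. Its accumulated rounding error is at most
\[
2^h(\kappa+2h)\,\delta/m\le3s\delta/m\le3\gamma
\]
in each coordinate. Rounding only increases $x-p$, so all these pairs satisfy $0\le x-p\le O(\gamma)$. In units of $2^h\delta/m$, Lemma~\ref{lem:sparse} therefore applies with $M=\Theta(\kappa g/\delta)$ and $b=O(|A_i|)$. There are $\nu=m/2^h$ nodes, so $\nu s=\kappa m$. By Lemma~\ref{lem:sparsity}, they take time
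\[
\Ot\Big(\sum_i\big(|A_i|\,g/\delta\big)^\alpha\Big)=\Ot\big((m/\delta)^\alpha\big).
\]
The root lists have coordinates $\Ot(\rho)$, so combining the layers takes time $\Ot((\rho/\delta)^\alpha)$. Thus the run is not aborted.

\smallskip
\emph{Error.}
In each cell and on each side of position $j$, replace the items of $X\triangle Y$ in layer $m$ by equally many candidates that are closest to position $j$. An added item is replaced by one that is at least as efficient, and a removed item by one that is at most as efficient. So each replacement changes the weight by at most $\delta/m$ and lowers the profit by at most $2\delta/m$. This is $O(\delta)$ for the whole layer.

With high probability each leaf receives at most $\kappa$ of these $O(m)$ items. Then the root list dominates their signed sum up to the rounding error $3\kappa\delta$. Summing over the $\Ot(1)$ layers, the run outputs a pair with weight at most $w(X)+\Ot(\delta)$ and profit at least $p(X)-\Ot(\delta)$.
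\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:weakred}]
Discard items heavier than $W$, and compute $P_0$ with $P_0\le\OPT\le2P_0$ by the standard greedy algorithm. Discard items with profit below $\eps P_0/n$. Put all items with weight below $\eps W/n$ into the solution. This costs at most $\eps\OPT$ in profit and $\eps W$ in weight.

Split the remaining items into $O(\log^2(n/\eps))$ classes by the dyadic ranges of weight and profit. Scale each class to $[1,2)$, and take the union of the lists of Lemma~\ref{lem:class} over all $k\le2/\eps$.

Fix an optimal solution, and let $t$ be the scaled weight of its part in one class. This part has scaled profit at least $t/2$. If $t=0$ or $t>2/\eps$, a greedy prefix approximates it with relative error $O(\eps)$. Otherwise $t\in(k/2,k]$ for one of our values of $k$. Then the list approximates this part with relative error $\Ot(\eps)$ in both weight and profit.

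Scale back and delete pairs with weight above $2W$. The other pairs have profit at most $4\OPT$. Round weights up to multiples of $\eps W$ and profits down to multiples of $\eps P_0$. The Pareto sum over all classes now takes time $\Ot(1/\eps^\alpha)$. It has a pair with weight at most $(1+\Ot(\eps))W$ that, together with the light items, has profit at least $(1-\Ot(\eps))\OPT$. We take the most profitable pair within this weight bound and trace it back. This visits each Pareto sum at most once.
\end{proof}

\end{document}
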